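\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincoro}[maintheorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\s}{\sigma}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{T_{\textsc{mix}}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
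\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Motion by curvature for the 2d stochastic Ising model]{Motion by curvature and cutoff for the 2d stochastic Ising model up to criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $\beta>\beta_c$ the phase boundaries of the heat-bath Glauber dynamics for the Ising model on $\Z^2$ converge, under diffusive scaling, to anisotropic motion by curvature. This was predicted by Lifshitz and by Spohn, and was known only at zero temperature. As a consequence, the mixing time in a box of side $L$ with plus boundary conditions is $(c_\beta+o(1))L^2$, with cutoff. The best previous upper bound was $L^{C(\beta)}$.

The key point is that an interface in equilibrium converges to the stochastic heat equation, with a strictly positive mobility. We obtain this without a spectral gap estimate for the interface, from a Perron--Frobenius argument for gradients of monotone observables and an exact conservation law of the planar model.
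\end{abstract}
\maketitle

\section{Introduction}

At inverse-temperatures above $\beta_c=\frac12\log(1+\sqrt2)$ the Ising model on $\Z^2$ has two pure phases, and its relaxation under Glauber dynamics is governed by the motion of the interfaces between them. Lifshitz~\cite{Lif} argued in 1962 that an interface moves with normal velocity proportional to its curvature, so that a droplet of diameter $L$ survives for a time of order $L^2$ (see also~\cite{HF}). Spohn~\cite{Spohn} made the prediction precise. When space is rescaled by $L$ and time by $L^2$, the velocity should be the product of the curvature, the equilibrium stiffness, and a direction-dependent \emph{mobility}. So far this has been proved only at zero temperature~\cite{LST1,LST2}, where the interface can be mapped to explicit particle systems.

At positive temperature the effort has gone into a weaker form of the prediction: in a box of side $L$ with plus boundary conditions (b.c.) the mixing time should have order $L^2$. For large $\beta$ it was bounded by $\exp(L^{1/2+o(1)})$ in~\cite{Mar94} and by $\exp(L^{o(1)})$ in~\cite{MT}. Lubetzky, Martinelli, Sly and Toninelli~\cite{LMST} obtained $L^{O(\log L)}$ for all $\beta>\beta_c$. Very recently Ganguly and Gheissari~\cite{GG} proved a polynomial bound $L^{C(\beta)}$. For a lower bound of $L^{2-o(1)}$ see~\cite{BM}.

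In this work we prove convergence to motion by curvature for all $\beta>\beta_c$. This determines the mixing time up to a factor $1+o(1)$.

The difficulty is that the Ising interface has overhangs and interacts with the bulk, so its drift is not a discrete Laplacian. The model is of non-gradient type, and the standard method for such models~\cite{Var} needs a spectral gap bound of the exact order as input. We use three observations instead. First, monotonicity forces slowly evolving observables to be functions of the macroscopic profile. Second, the gradient of an increasing observable is non-negative and solves an equation with a Perron--Frobenius structure, which determines it near the interface up to a scalar. Third, an algebraic identity of the planar model computes this scalar and shows that the mobility is positive.

\subsection{The stochastic Ising model and its pure phases}
Fix $\beta>\beta_c$. For $A\subset\Z^2$ let $\pi^\pm_A$ be the nearest-neighbor Ising measure on $A$ with zero field and $\pm$ b.c. Let $\pi^\pm_\infty$ be the two pure phases and $m=\pi^+_\infty(\s_0)>0$. Write $\Sigma_x$ for the sum of the four spins adjacent to $x$.

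Each site carries a rate one Poisson clock on the time axis $\R$, and each ring carries an independent uniform mark in $[0,1]$. We call this data the \emph{noise}. In the heat-bath dynamics, when the clock at $x$ rings, $\s_x$ becomes $+1$ if the mark is at most $\frac12(1+\tanh\beta\Sigma_x)$ and $-1$ otherwise. All processes below are driven by the same noise. This coupling preserves the order of initial and boundary conditions. Starting on $\Z^2$ from all-plus or all-minus at time $-T$ and letting $T\to\infty$ defines stationary processes $X^+\ge X^-$ with marginals $\pi^\pm_\infty$.

Finally, $\tmix(\eps)$ is the first time at which the dynamics in $\Lambda_L=\{1,\dots,L\}^2$ with plus b.c.\ is within total-variation distance $\eps$ of $\pi^+_{\Lambda_L}$ from every initial state.

\subsection{Main results}
Let $\tau_\beta(\theta)$ be the surface tension, normalized as in~\cite{LMST} and extended to a norm on $\R^2$. The \emph{mobility} $\mu(s)$ at slope $s$ is defined in Theorem~\ref{th:she} below. Set
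\begin{equation}\label{eq:alpha}
\alpha(\theta)=\mu(\tan\theta)\cos\theta\,\big(\tau_\beta(\theta)+\tau_\beta''(\theta)\big)\qquad(|\theta|\le\pi/4),
\end{equation}
and extend $\alpha$ with period $\pi/2$. This function is continuous and strictly positive. The motion with normal velocity $\alpha(\theta)$ times the curvature has the level-set formulation
\begin{equation}\label{eq:level}
\partial_tu=\alpha(\arg\nabla u)\,|\nabla u|\operatorname{div}\big(\nabla u/|\nabla u|\big),\qquad u(\cdot,0)=u_0 .
\end{equation}
It has a unique viscosity solution when $u_0$ is continuous and constant outside a compact set~\cite{CGG,GGIS}. For $U\subset\R^2\times\R$ put $U_L=\{(x,t)\in\Z^2\times\R:(x/L,t/L^2)\in U\}$.

\begin{maintheorem}\label{th:mcf}
Let $\beta>\beta_c$ and let $u$ solve~\eqref{eq:level}. Let $X$ be the heat-bath dynamics on $\Z^2$ with $X_0(x)=\sgn u_0(x/L)$ whenever $u_0(x/L)\ne0$. If $U\subset\R^2\times(0,\infty)$ is a compact set on which $u>0$, then
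\[
\lim_{L\to\infty}\mathbb P\big(X_t(x)=X_t^+(x)\text{ for all }(x,t)\in U_L\big)=1 .
\]
The same holds with $X^-$ in place of $X^+$ if $u<0$ on $U$.
\end{maintheorem}

Thus on each side of the moving curve the system coincides, spin by spin, with a pure phase in equilibrium.

\begin{maincoro}\label{cor:cutoff}
For every $\beta>\beta_c$ and $\eps\in(0,1)$,
\[
\lim_{L\to\infty}\frac{\tmix(\eps)}{L^2}=t_*:=\Big(\int_0^{2\pi}\alpha(\theta)\,d\theta\Big)^{-1}.
\]
\end{maincoro}

Both results come from a theorem on a single interface in equilibrium. For integers $|k|\le2\ell$, the \emph{Dobrushin box} is
$\Lambda=\{1,\dots,\ell-1\}\times\{j:|j-k/2|\le3\ell\}$.
Its b.c.\ are $+$ on the South side, on the West side up to height $0$ and on the East side up to height $k$, and $-$ elsewhere. From now on $\pi$ denotes the Gibbs measure of this box. Each configuration has one open contour $\g$. Its height in column $i$ is
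\[
H_i=\#\{j\ge1:(i,j)\text{ is below }\g\}-\#\{j\le0:(i,j)\text{ is above }\g\},
\]
with $H_0=0$ and $H_\ell=k$. Put $s_\ell=k/\ell$, and define $h\in C[0,1]$ by linear interpolation of $h(i/\ell)=\ell^{-1/2}(H_i-s_\ell i)$. Let $\chi(s)=1/\partial_s^2\tau_\beta\big((1,s)\big)$.

\begin{maintheorem}\label{th:she}
For every $\beta>\beta_c$ there is an even continuous function $\mu$ on $[-2,2]$, with $\mu\ge(2m\cosh^22\beta)^{-1}$, such that the following holds. Let $\ell\to\infty$ with $s_\ell\to s$, and let $h_t$ be the value of $h$ at time $t\ell^2$ for the stationary dynamics in $\Lambda$. Then for every $T$ the process $h_t(\xi)$ converges in law, in the uniform topology on $[0,T]\times[0,1]$, to the stationary solution of
\begin{equation}\label{eq:she}
\partial_th=D(s)\,\partial_\xi^2h+\sqrt{2\mu(s)}\,\dot W,\qquad h_t(0)=h_t(1)=0,
\end{equation}
where $D=\mu/\chi$ and $\dot W$ is space-time white noise.
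\end{maintheorem}

For a graph $x_2=g(x_1,t)$ with $|\partial_1g|\le1$, the motion~\eqref{eq:level} reads $\partial_tg=D(\partial_1g)\partial_1^2g$. So the mobility of the macroscopic motion equals the strength of the equilibrium noise, which is the Einstein relation. Formula~\eqref{eq:mu} expresses $\mu$ through a harmonic function of the infinite interface. We treat only the heat-bath rates, and we obtain neither a closed formula for $\mu$ nor a rate of convergence.

\subsection{Related work}
Motion by curvature has been derived for Ising models with Kac interactions, whose range diverges~\cite{DOPT,KS}. For effective interface models, which have neither bulk nor overhangs, see~\cite{FS} for the hydrodynamic limit and~\cite{GOS,Posta} for equilibrium fluctuations. Phase ordering on $\Z^2$ from strongly biased initial data was recently proved in~\cite{GS}.

The only mixing estimate specific to low temperature that we use is the bound of~\cite{LMST}, in boxes of polylogarithmic size. Our static input is the random-line representation~\cite{PV1,PV2} and Ornstein--Zernike theory~\cite{CIV1,CIV2,GI,OV1,OV2}.

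Several ideas are borrowed. Theorem~\ref{th:liouville} plays the role of Varadhan's characterization of closed forms~\cite{Var}, and its proof is a discrete analogue of the Helffer--Sj\"ostrand representation used in~\cite{NS,GOS}. The identity~\eqref{eq:kunsch} is a form of K\"unsch's discovery~\cite{Kun} that a certain irreversible dynamics preserves the planar Ising measure (see also~\cite{GB}). Working at the scale where drift and fluctuations are comparable follows the proofs of the Einstein relation in~\cite{LR,GMP}. The passage from local barriers to the level-set flow is in the spirit of~\cite{BS}.

In \S\ref{sec:scheme} and \S\ref{sec:cutoff} we deduce Theorem~\ref{th:mcf} and Corollary~\ref{cor:cutoff} from Theorem~\ref{th:she}. The latter is proved in \S\S\ref{sec:static}--\ref{sec:she}.

\section{Preliminaries}\label{sec:prelim}

Constants $c,C$ depend on $\beta$ and on the test functions under consideration. A quantity is \emph{negligible} if it is $O(\ell^{-n})$ for every $n$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. A function is \emph{local} if it depends on finitely many spins. We write $f_x=f\circ\vartheta_x$, where $(\vartheta_x\s)_y=\s_{x+y}$.

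\subsection{Gradients}
Let $\s^x$ be $\s$ flipped at $x$. Let $\nabla_xf$ be the value of $f$ with $\s_x=+1$ minus its value with $\s_x=-1$. Put
\[
\eta_x=\tfrac12(\s_x-\tanh\beta\Sigma_x),\qquad w_x=\tfrac14(1-\tanh^2\beta\Sigma_x)\ge c .
\]
The generator and Dirichlet form are $\cL f=-\sum_x\eta_x\nabla_xf$ and $\cE(f,g)=\sum_x\pi(w_x\nabla_xf\,\nabla_xg)$. We will often use
\begin{align}
\pi(\eta_x\,f g)&=\pi(w_x\,g\nabla_xf)\quad\text{if $g$ does not depend on $\s_x$},\label{eq:ibp}\\
\nabla_x(fg)&=f\,\nabla_xg+g(\s^x)\nabla_xf .\label{eq:prod}
\end{align}

\subsection{The pure phases}
For $A\subset A'\subset\Z^2$ and local $f,g$,
\begin{equation}\label{eq:pure}
|\pi^+_A(f_x)-\pi^+_{A'}(f_x)|\le Ce^{-c\dist(x,A'\setminus A)},\qquad |\Cov_{\pi^+_A}(f_x,g_y)|\le Ce^{-c|x-y|}.
\end{equation}
These are standard consequences of the GHS and FKG inequalities and the exponential decay of the truncated two-point function~\cite{BLP,CCS}. By~\cite[Corollary~2]{LMST}, in a square of side $n=2^j-1$ with plus b.c.,
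\begin{equation}\label{eq:lmst}
\tmix(1/2e)\le n^{C\log n}.
\end{equation}
Whenever we apply~\eqref{eq:lmst}, the side is chosen of this form.

\subsection{Contours and the random-line representation}
We fix one splitting rule for contours, as in~\cite[\S2]{LMST}. The open contour $\g$ runs from $z_L=(\frac12,\frac12)$ to $z_R=(\ell-\frac12,k+\frac12)$. Conditioning on $\g$ \emph{freezes} the spins adjacent to its edge-boundary $\Delta(\g)$. The other spins form a plus-b.c.\ Ising model below $\g$ and an independent minus-b.c.\ model above it. Thus~\eqref{eq:pure} applies to $\pi(\cdot\mid\g)$.

For a subgraph $\mathcal G$ of the dual lattice let $Z(\mathcal G)$ be the sum of $e^{-2\beta|E|}$ over its even edge sets $E$. Put
\begin{equation}\label{eq:q}
q_{\mathcal G}(\g)=e^{-2\beta|\g|}Z(\mathcal G\setminus\Delta(\g))/Z(\mathcal G),
\end{equation}
and let $q$ be the limit in the whole plane. We need the following facts~\cite{PV1,PV2,CIV1}.
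\begin{enumerate}[(i)]
\item $\pi(\g)$ is proportional to $q_{\Lambda^*}(\g)$, and $q_{\Lambda^*}(\g)\ge q(\g)$ for $\g\subset\Lambda^*$.
\item The total $q_{\mathcal G}$-weight of contours from $y$ to $z$ is the two-point function of the dual, high-temperature, model on $\mathcal G$. In the plane it equals $\Gamma(z-y)$, where $\Gamma(y)\asymp(1+|y|)^{-1/2}e^{-\tau_\beta(y)}$.
\item The total $q_{\mathcal G}$-weight of contours from $y_0$ to $y_n$ that visit $y_1,\dots,y_{n-1}$ in this order is at most $\prod_j\Gamma(y_j-y_{j-1})$.
\item $\tau_\beta(y)+\tau_\beta(z)-\tau_\beta(y+z)\ge c(|y|+|z|-|y+z|)$.
\end{enumerate}

The \emph{corners} of a site $x$ are the four nearest dual vertices. Let $\lambda_x=0$ if $\g$ avoids them. Otherwise let $\lambda_x-1$ be the diameter of the part of $\g$ between its first and last visits to them. Flipping $\s_x$ alters only this part of $\g$. Define
\[
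N_i=2+\diam\big(\g\cap\{|y_1-i|\le\tfrac12\}\big)+\sum_{x:\,x_1=i}\big(\lambda_x(\s)+\lambda_x(\s^x)\big).
\]
At most $N_i$ sites of column $i$ have a corner on $\g$, so at most $N_i$ are frozen. Also $|\g|\le C\sum_iN_i$, and
\begin{equation}\label{eq:gradH}
|\nabla_xH_i|\le CN_{x_1}\mathbf 1\{|i-x_1|\le N_{x_1}\}.
\end{equation}

\begin{Lemma}\label{lem:rough}
For every $p<\infty$, uniformly in $\ell,k,i,j$, the $L^p(\pi)$ norms satisfy
\[
\|N_i\|_p\le C_p,\qquad\|H_i-H_j-s_\ell(i-j)\|_p\le C_p|i-j|^{1/2}.
\]
\end{Lemma}

The proof is in \S\ref{sec:static}. In particular, for each $\eps>0$, w.o.p.\ $N_i\le\ell^\eps$ and $|H_i-s_\ell i|\le\ell^{1/2+\eps}$ for all $i$.

\subsection{The Ornstein--Zernike representation}
The next result combines the decomposition of~\cite{CIV1,CIV2} with the factorization of~\cite{OV1}. See~\cite{OV2} for the combined statement, and~\cite{GI,IOSV} for its use for Peierls contours.

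\begin{Theorem}\label{th:oz}
Fix a unit vector $\bn$ and let $\bt=\nabla\tau_\beta(\bn)$. There are finite measures $\rho_L,\rho_R$ and a probability measure $\mathsf p$ on finite paths, under each of which the diameter has an exponential tail, with the following properties.
\begin{enumerate}[(a)]
\item For $y$ in an open cone around $\bn$, the measure $e^{\bt\cdot y}q$ on contours with displacement $y$ is within total-variation distance $Ce^{-c|y|}$ of the image under concatenation of $\sum_n\rho_L\otimes\mathsf p^{\otimes n}\otimes\rho_R$, restricted to total displacement $y$.
\item The displacement $V$ of a $\mathsf p$-distributed piece satisfies $\bt\cdot V\ge c\diam$, and its support generates $\Z^2$. Near $\bt$, the curve $\{\bt':\mathsf p(e^{(\bt'-\bt)\cdot V})=1\}$ is the boundary of the Wulff shape, that is, the range of $\nabla\tau_\beta$.
\end{enumerate}
\end{Theorem}

\section{A comparison scheme for curved interfaces}\label{sec:scheme}

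In this section we prove Theorem~\ref{th:mcf}, modulo Lemma~\ref{lem:rough} and Theorem~\ref{th:she}. The latter is not used in \S\ref{sec:relax}.

A \emph{trajectory} in a space-time region is any right-continuous spin process that obeys the update rule there. A \emph{discrepancy} of a trajectory $X$ is a point $(x,t)$ with $X_t(x)>X^-_t(x)$. A new discrepancy can only be created next to an existing one.

\subsection{Relaxation inside a phase}\label{sec:relax}
Put $r=\lceil\ell^{1/30}\rceil$. Let $\hat X^\pm_t(x)$ be the spin at $(x,t)$ of the dynamics in the square of radius $r$ around $x$ with $\pm$ b.c., started from all-$\pm$ at time $\lfloor t\rfloor-r$. Then $\hat X^-\le X^-\le X^+\le\hat X^+$. We always work in a space-time window of size polynomial in $\ell$, and call the noise \emph{regular} if $\hat X^\pm=X^\pm$ throughout it.

\begin{Lemma}\label{lem:relax}
\begin{enumerate}[(a)]
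\item The noise is regular w.o.p.
\item Let $Z$, $Z^\top$, $Z^\bot$ be the dynamics in the Dobrushin box started from $\pi$, all-plus and all-minus. W.o.p., for all $t\in[r,r+1]$ and $x\in\Lambda$,
\begin{align*}
Z_t(x)&=Z^\top_t(x)\ge X_t^+(x)\quad\text{if }x_2\le H_{x_1}(Z_0)-r^3,\\
Z_t(x)&=Z^\bot_t(x)\le X_t^-(x)\quad\text{if }x_2\ge H_{x_1}(Z_0)+r^3.
\end{align*}
\end{enumerate}
\end{Lemma}

\begin{proof}
A disagreement between two processes at a site persists until the next integer time with probability at least $1/e$. The processes being compared are ordered. For the equalities it therefore suffices to show that their means at a fixed site and integer time differ negligibly.

By~\eqref{eq:lmst}, the dynamics with plus b.c.\ in a square $Q$ of side $n\asymp\log^2\ell$ is at negligible distance from equilibrium after time $r$. Centering $Q$ at $x$ and using monotonicity and~\eqref{eq:pure}, the mean of $\hat X^+_t(x)$ is at most $m$ plus a negligible term. This proves (a).

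For (b), choose $Q\subset\Lambda$ containing all sites of $\Lambda$ within distance $n/3$ of $x$. The same argument bounds the mean of $Z^\top_t(x)$ by $\pi^+_\Lambda(\s_x)$ plus a negligible term. By Lemma~\ref{lem:rough}, w.o.p.\ every $x$ with $x_2\le H_{x_1}-r^3$ lies below $\g$ at distance more than $r^2$ from it. Given such a $\g$, the law of $Z_0$ within distance $r^2$ of $x$ dominates $\pi^+_\Lambda$, and all boundary spins in this range are $+$. W.o.p.\ no chain of updates travels distance $r^2$ in time $r+1$. So the conditional mean of $Z_t(x)$ is at least $\pi^+_\Lambda(\s_x)$ minus a negligible term, and w.o.p.\ $Z_t^\top(x)\ge X^+_t(x)$. The second line is symmetric.
\end{proof}

The next lemma lets us replace a pure phase by constant boundary conditions. Let $\tilde Z$ be the dynamics in a cylinder $A\times[t',t'']$ with given initial and boundary spins, which we call its \emph{data}. Let $\cN^\pm$ be the set of points of $(A\cup\partial A)\times[t',t'']$ within sup-distance $2r$ of a $\pm$ datum.

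\begin{Lemma}\label{lem:compare}
Suppose that the noise is regular and that $X$ is a trajectory in the cylinder. If $X\le X^-$ on $\cN^-$ at all times before $t$, then $X\le\tilde Z$ outside $\cN^-$ up to and including time $t$. The same holds with signs and inequalities reversed.
\end{Lemma}

\begin{proof}
At points farther than $2r-2$ from every minus datum, monotonicity gives $\tilde Z\ge\hat X^-=X^-$. So $X\le\tilde Z$ holds at the points of $\cN^-$ that border its complement. It also holds at the plus data. An update preserves the order of two processes that are ordered at the four neighbors, so there is no first violation outside $\cN^-$.
\end{proof}

\subsection{The barrier estimate}
The following proposition says that discrepancies cannot overtake a curve moving faster than the flow, unless they enter from the boundary of the region considered.

\begin{Proposition}\label{prop:barrier}
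Let $U\subset\R^2\times\R$ be a compact box and $U'$ a compact subset of its interior. Let $g(x_1,t)$ be smooth, with
\[
|\partial_1g|\le\tfrac32\quad\text{and}\quad\partial_tg>D(\partial_1g)\,\partial_1^2g\qquad\text{on }U.
\]
Put $\Psi(x,t)=x_2-Lg(x_1/L,t/L^2)$. With probability $1-O(L^{-2})$ the following holds for every trajectory in $U_L$. For each discrepancy $p\in U'_L$ there is an earlier discrepancy $p'\in U_L$, at rescaled distance $o(1)$ from $\partial U$, with $\Psi(p')>\Psi(p)$.
\end{Proposition}

Let $K$ be a large constant, let $\ell$ be an even integer with $\ell\sim(KL)^{2/3}$, and put $d=\ell^2/L\sim K\sqrt\ell$. Over width $\ell$ and time $\ell^2$ the curve bends and moves by an amount of order $d$, which is $K$ times the size of equilibrium fluctuations.

Fix a column $i_0$, a time $t_0$ and a level $y$. Let $s,b,V$ be the values of $\partial_1g,\partial_1^2g,\partial_tg$ at $(i_0/L,t_0/L^2)$. Introduce the coordinates
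\[
\bar x=\frac{x_1-i_0}\ell,\qquad\bar t=\frac{t-t_0}{\ell^2},\qquad\bar y=\frac{x_2-y-Lg(i_0/L,t_0/L^2)-s(x_1-i_0)}d .
\]
On bounded sets of these coordinates,
\begin{equation}\label{eq:taylor}
(\Psi-y)/d=\bar y-\tfrac b2\bar x^2-V\bar t+o(1).
\end{equation}
Fix a smooth even function $\psi\ge0$ that vanishes on $[-\frac14,\frac14]$ and has $\psi(\frac12)=1$. Let $\varphi_{\bar t}$ solve the heat equation with diffusivity $D(s)$ on $[-\frac12,\frac12]$, with $\varphi_0=\frac b2\bar x^2+\psi$ and constant boundary values. For $|\bar x|\le\frac18$ we have $\varphi_{\bar t}=\frac b2\bar x^2+D(s)b\bar t+o(\bar t)$ as $\bar t\to0$. So there are $t_1,\delta\in(0,1)$, depending only on $g$ and $U$, such that $|V|t_1\le1$ and
\begin{equation}\label{eq:gain}
\varphi_{\bar t}(\bar x)\le\tfrac b2\bar x^2+V\bar t-9\delta\qquad\text{for }|\bar x|\le\tfrac18,\ \bar t\in[t_1/2,t_1].
\end{equation}
Fix a constant $R\ge\sup|\varphi|+|b|+|V|+7$. The \emph{block} and its \emph{core} are
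\[
\{|\bar x|<\tfrac12,\ |\bar y|\le R,\ 0\le\bar t\le t_1\}\quad\text{and}\quad\{|\bar x|\le\tfrac18,\ \tfrac{t_1}2\le\bar t\le t_1,\ y-\delta d\le\Psi\le y\}.
\]
Let $\tilde Z$ be the dynamics in the block whose data are $+$ exactly where $\bar y\le\varphi_0(\bar x)+3\delta$. Call the block \emph{good} if $\tilde Z\le\hat X^-$ on its core. This event depends only on the noise in the block.

\begin{Lemma}\label{lem:block}
\begin{enumerate}[(a)]
\item If the noise is regular and the block is good, then every discrepancy in the core is strictly preceded by a discrepancy, in the block or on its boundary, with $\Psi\ge y+2\delta d$.
\item For every $\eps>0$, if $K$ and then $L$ are large enough, each block in $U_L$ is good with probability at least $1-\eps$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By~\eqref{eq:taylor} and the choice of $\psi,t_1,R$, we have $\Psi\ge y+2\delta d$ on $\cN^-$. If there is no earlier discrepancy in $\cN^-$, Lemma~\ref{lem:compare} gives $X\le\tilde Z\le X^-$ at the given point of the core. This proves (a).

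For (b), by compactness we may assume that $(s,b,V)$ converges as $L\to\infty$. Take a translate of a Dobrushin box with the same columns as the block, whose contour has its endpoints at $\bar y=\varphi_0(\frac12)+5\delta+o(1)$. Start a dynamics $Z$ in it at time $t_0-2r$, from an independent sample of $\pi$ conditioned on
\[
\big\|h-K\big(\varphi_0(\cdot-\tfrac12)-\varphi_0(\tfrac12)\big)\big\|_\infty<1 .
\]
This event has positive limiting probability. The solution of~\eqref{eq:she} is the heat flow of its initial condition plus an independent continuous Gaussian field, whose law does not depend on $K$. So by Theorem~\ref{th:she}, if $K$ is large then with probability at least $1-\eps/2$ the height function of $Z$ stays within $\delta$ of $\varphi_{\bar t\vee0}+5\delta$, in the coordinate $\bar y$, until $\bar t=t_1$.

Apply Lemma~\ref{lem:relax}(b) at unit time intervals. This is legitimate because the initial law has bounded density with respect to $\pi$. We obtain $Z\ge X^+$ on the set $\cN^+$ of $\tilde Z$. By~\eqref{eq:taylor} and~\eqref{eq:gain}, the core lies above $\varphi_{\bar t}+7\delta$, so also $Z\le X^-$ on the core. Lemma~\ref{lem:compare}, with signs reversed, now gives $\tilde Z\le Z\le X^-=\hat X^-$ on the core.
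\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
Cover space-time by cores, taking $i_0,t_0,y$ to be multiples of $\lfloor\ell/4\rfloor$, $t_1\ell^2/2$ and $\delta d$. The cores are then indexed by $\Z^3$, and we call the last index the \emph{level}. A block meets only blocks within index distance $C$, where $C$ does not depend on $K$.

Start from a core containing $p$ and iterate the following step. Take an earliest discrepancy in the current core. If the block is good, Lemma~\ref{lem:block}(a) gives a strictly earlier discrepancy in a core of higher level. If it is bad, there is a strictly earlier discrepancy at the same site or a neighboring one, and it lies in an adjacent core. Move to that core. Stop when the block of the current core, with its boundary, is not contained in $U_L$.

The earliest discrepancy times strictly decrease, so the cores visited are distinct. The number $n$ of steps is at least $cL/\ell$. There are at most $L^CC^n$ possible sequences of $n$ cores. By Lemma~\ref{lem:block}(b) and the finite range of dependence, a given sequence has more than $n/4$ bad blocks with probability at most $2^n\eps^{n/C}$. For small $\eps$, w.o.p.\ no sequence with $n\ge cL/\ell$ has so many. The level then increases by at least $3n/4-n/4$, and the last discrepancy found is the required $p'$.
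\end{proof}

\begin{Corollary}\label{cor:disc}
Let $C_0=3\max\alpha$, and fix $x_0\in\R^2$, $t_0\in\R$ and $\varrho,\eps>0$. With probability $1-O(L^{-2})$ the following holds, in rescaled coordinates, for every trajectory in $\{|x-x_0|\le\varrho,\ t\ge t_0-\eps\}$. If it has no discrepancy in this set up to time $t_0$, then it has none in
\[
\big\{|x-x_0|^2\le\varrho^2/2-C_0(t-t_0),\quad t_0\le t\le t_0+\varrho^2/(4C_0)\big\}.
\]
\end{Corollary}

\begin{proof}
This disc shrinks strictly faster than the flow. So its lateral surface can be covered by the interiors of finitely many small sets $U'$ to which Proposition~\ref{prop:barrier} applies after a lattice rotation, with the disc given locally by $\Psi\ge0$. The first discrepancy in the shrinking disc has a neighbor outside it, hence lies in one of these sets. The proposition then produces an earlier discrepancy, either in the shrinking disc or in the initial cylinder. This is a contradiction.
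\end{proof}

\subsection{Proof of Theorem~\ref{th:mcf}}
We prove the following one-sided statement, which includes time $0$. For every compact $U\subset\{u<0\}\subset\R^2\times[0,\infty)$,
\begin{equation}\label{eq:onesided}
\text{almost surely, }X\le X^-\text{ on }U_L\text{ for all large }L .
\end{equation}
The theorem follows by symmetry, since $X\ge\hat X^-$ after time $r+1$ and the noise is regular w.o.p.

We may increase $X$ by setting $X_t=X_0\vee X_t^-$ for $t\le0$ and running the dynamics from there. Then $X$ is a trajectory at all real times over compact subsets of $\{u_0<0\}$, with no discrepancy there for $t\le0$.

Let $\cK\subset\R^2\times[0,\infty)$ be the closed set of limit points, as $L\to\infty$, of rescaled discrepancies at non-negative times. By Borel--Cantelli, almost surely the conclusions of Proposition~\ref{prop:barrier} and Corollary~\ref{cor:disc} hold for all large $L$, for all rational parameters, all polynomials $g$ with rational coefficients and all lattice rotations. The corollary with $t_0=0$ gives $\cK\cap\{t=0\}\subset\{u_0\ge0\}$.

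We claim that $\mathbf 1_\cK$ is a viscosity subsolution of~\eqref{eq:level}. Let $\mathbf 1_\cK-\phi$ have a strict local maximum at $p=(x,t)$, with $t>0$ and $\phi$ smooth. The case $p\notin\cK$ is trivial, so let $p\in\cK$. Then $\phi>\phi(p)$ at all other nearby points of $\cK$.

Suppose that $\nabla\phi(p)\ne0$. After a lattice rotation, $\{\phi\ge\phi(p)\}$ is locally $\{x_2\le g(x_1,t)\}$, with $|\partial_1g|\le1$ at $p$. The required inequality is $\partial_tg\le D(\partial_1g)\partial_1^2g$ at $p$. If it fails, it fails on a small rational box $U$ around $p$. On $\cK\cap\partial U$ the function $x_2-g$ is strictly smaller than at $p$. Both properties survive replacing $g$ by a nearby rational polynomial. This contradicts Proposition~\ref{prop:barrier}.

If $\nabla\phi(p)=0$, it suffices to treat the case $\nabla^2\phi(p)=0$ and show that $\partial_t\phi(p)\le0$ (see~\cite{BG} and~\cite[\S2.2]{Giga}). If $\partial_t\phi(p)>0$, then for small $\varrho$ the set $\cK$ avoids the disc of radius $2\varrho$ around $x$ during $[t-\varrho^2/(4C_0),t-\varrho^2/(8C_0)]$. Corollary~\ref{cor:disc} then gives $p\notin\cK$, a contradiction.

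Let $\Phi$ be continuous and non-decreasing, equal to $0$ on $(-\infty,-\eps]$ and to $1$ on $[0,\infty)$. Then $\Phi(u)$ is also a viscosity solution, and the comparison principle~\cite{GGIS} gives $\mathbf 1_\cK\le\Phi(u)$. As $\eps$ is arbitrary, $\cK\subset\{u\ge0\}$, which is~\eqref{eq:onesided}. \qed

\section{Cutoff for the square with plus boundary}\label{sec:cutoff}

Theorem~\ref{th:mcf} will bring the system in $\Lambda_L$ above $\pi^+_\infty$. The next lemma shows that the layer near the walls then relaxes in time $o(L^2)$. As in~\cite{GG}, we change the domain one site at a time.

\begin{Lemma}\label{lem:wall}
The dynamics in $\Lambda_L$ with plus b.c.\ started from $\pi^+_\infty$ and from all-plus agree at time $4L^{3/2}$ with probability $1-o(1)$.
\end{Lemma}

\begin{proof}
Let $Q$ be a square of side $n\asymp\log^2L$ and let $A\subset\partial\Lambda_L$. We first show that the dynamics in $Q\setminus A$ with plus b.c.\ mixes in time $\exp(Cn^{1/4})=L^{o(1)}$.

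Let $S$ be the set of sites of $Q\setminus A$ within distance $n^{1/4}$ of $\partial\Lambda_L$. Run the dynamics from all-plus and all-minus for time $\exp(n^{1/4})$. At $x\notin S$, the first process lies below the plus-b.c.\ dynamics in a square of side $\asymp n^{1/4}$ in $Q\setminus A$ around $x$. The second lies above the plus-b.c.\ dynamics in $Q$. By~\eqref{eq:lmst} and~\eqref{eq:pure}, both means are within $n^{-10}$ of $\pi^+_Q(\s_x)$. So the two processes agree off $S$ with probability $1-O(n^{-8})$.

Now censor all updates outside $S$. Since $S$ has cut-width $O(n^{1/4})$, its dynamics mixes in time $\exp(Cn^{1/4})$ for any b.c.~\cite{Mar99}. After a time of this form the two censored laws are within $O(n^{-8})$. By the censoring inequality~\cite{PW} the uncensored laws lie stochastically between them. So the uncensored processes agree with probability $1-O(n^{-6})$, as claimed.

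Let $\Lambda'$ be the concentric square of side $3L$, and enumerate $\partial\Lambda_L$ as $y_1,\dots,y_{4L}$. Put $\Lambda^j=\Lambda'\setminus\{y_1,\dots,y_j\}$ and $\pi_j=\pi^+_{\Lambda^j}$. By the bound just proved and the argument of Lemma~\ref{lem:relax}(a), the dynamics in $\Lambda^j$ from $\pi_j$ and from all-plus agree at time $\sqrt L$ with probability $1-O(L^{-2})$.

Setting $\s_{y_j}=+1$ in a sample of $\pi_{j-1}$ gives a law of bounded density with respect to $\pi_j$, so the same conclusion holds from this law. Start from $\pi_0$, whose restriction to $\Lambda_L$ is within $o(1)$ of $\pi^+_\infty$, and run the dynamics in $\Lambda^1,\dots,\Lambda^{4L}$ for time $\sqrt L$ each. By induction, the law after stage $j$ is within $O(jL^{-2})$ of $\pi_j$. After the last stage the process agrees, with probability $1-O(1/L)$, with the one restarted from all-plus at the beginning of that stage. It lies below the dynamics in $\Lambda_L$ with the same initial state, which proves the lemma.
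\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cutoff}]
If $\tilde\alpha$ is smooth, positive and $\pi$-periodic, a smooth strictly convex curve moving by $\tilde\alpha$ times its curvature stays smooth and convex until its area vanishes~\cite{Gage}. The area decreases at rate $\int_0^{2\pi}\tilde\alpha$. Such curves are outer barriers for~\eqref{eq:level} when $\tilde\alpha<\alpha$ and inner barriers when $\tilde\alpha>\alpha$. Hence, if $u_0$ is negative inside a square of area $a$ and positive outside it, then $u>0$ everywhere for $t>at_*$, while $\{u(\cdot,t)<0\}$ is nonempty for $t<at_*$. Moreover $u>0$ outside the square at all times.

The dynamics in $\Lambda_L$ from all-minus dominates the dynamics on $\Z^2$ started from $-$ on $\Lambda_L$ and $+$ elsewhere. By Theorem~\ref{th:mcf}, it lies above $X^+$ at time $(t_*+\delta)L^2$ with probability $1-o(1)$. By Lemma~\ref{lem:wall} it couples with the dynamics from all-plus in a further time $4L^{3/2}$. This is the upper bound.

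For the lower bound let $X$ start on $\Z^2$ from $-$ on the concentric square of area $(1-\delta)L^2$ and $+$ elsewhere. By~\eqref{eq:onesided} with signs reversed, $X\ge X^+$ near $\partial\Lambda_L$ during $[0,t_*L^2]$. By Lemma~\ref{lem:compare}, the dynamics in $\Lambda_L$ from all-minus lies below $X$ away from the walls. At time $(1-2\delta)t_*L^2$ it therefore lies below $X^-$ on a fixed macroscopic disc, and has negative magnetization there with probability $1-o(1)$. This event has probability $o(1)$ under $\pi^+_{\Lambda_L}$.
\end{proof}

\section{Equilibrium estimates for the open contour}\label{sec:static}

\subsection{Proof of Lemma~\ref{lem:rough}}
Let $\bn_\ell$ be the direction of $z_R-z_L$, let $\bt_\ell=\nabla\tau_\beta(\bn_\ell)$, and put $\hat\Gamma(y)=e^{\bt_\ell\cdot y}\Gamma(y)$. Taking $y+z=M\bn_\ell$ in (iv) and letting $M\to\infty$ gives $\tau_\beta(y)-\bt_\ell\cdot y\ge c(|y|-\bn_\ell\cdot y)$. Thus
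\begin{equation}\label{eq:hatG}
\hat\Gamma(y)\le C(1+|y|)^{-1/2}e^{-c(|y|-\bn_\ell\cdot y)} .
\end{equation}
In particular the column sums of $\hat\Gamma$ are bounded, and $\hat\Gamma$ decays exponentially outside any cone around $\bn_\ell$.

Move $z_L$ and $z_R$ horizontally into $\Lambda^*$ by a large constant. By (iii) and~\eqref{eq:hatG}, the contours between the new points that leave $\Lambda^*$ carry at most half of the $q$-weight. So (i), (ii) and the GKS inequality give
\begin{equation}\label{eq:Z}
\textstyle\sum_\g q_{\Lambda^*}(\g)\asymp\Gamma(z_R-z_L).
\end{equation}
Together with (iii), this yields
\begin{equation}\label{eq:visit}
\pi(\g\text{ visits }y_1,\dots,y_n\text{ in order})\le C\sqrt\ell\;\hat\Gamma(y_1-z_L)\hat\Gamma(y_2-y_1)\cdots\hat\Gamma(z_R-y_n).
\end{equation}
Fix the differences $y_j-y_1$ and sum over $y_1$ in one column. If $|y_n-y_1|\le\ell/2$, one of the two outer factors is $O(\ell^{-1/2})$. The sum is then at most $C$ times the product of the inner factors. In the other case we lose a factor $\sqrt\ell$.

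With $n=2$ and horizontal separation at most one, this gives an exponential tail for the diameter in the definition of $N_i$. With $n=3$ and $y_1,y_3$ corners of the same site, it gives $\sum_{x_1=i}\pi(\lambda_x>j)\le Ce^{-cj}$. The same holds for $\lambda_x(\s^x)$, since $\pi(\s^x)\le C\pi(\s)$. H\"older's inequality now bounds $\|N_i\|_p$. Finally, $n=2$ with horizontal separation $|i-j|\le\ell/8$ gives the second bound of the lemma, since $H_i$ is within $N_i$ of every point of $\g$ in column $i$. Larger separations follow from the triangle inequality. \qed

\subsection{The infinite interface}
From now on $s_\ell\to s$. Let $\cX$ be the space of pairs $(\s,\g)$, where $\s\in\{\pm1\}^{\Z^2}$ and $\g$ is a nonempty set of oriented dual edges, with the product topology. The sets $\{\dist(0,\g)\le n\}$ are compact.

Apply Theorem~\ref{th:oz} in the direction of $(1,s)$. Let $\g$ be a doubly infinite concatenation of independent $\mathsf p$-pieces. One of them starts at $z_L$, and we call its displacement $V=(V_1,V_2)$. Given $\g$, freeze the spins adjacent to $\Delta(\g)$, and sample the others from the plus state below $\g$ and the minus state above it. Define a $\s$-finite measure on $\cX$ by
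\[
\Pi_s(f)=\frac1{\mathbb EV_1}\,\mathbb E\sum_{x\,:\,0\le\bt\cdot(x-z_L)<\bt\cdot V}f_x(\s,\g).
\]
All other contours are almost surely finite. So $\g$ is a function of $\s$, and we may regard $\Pi_s$ as a measure on spin configurations.

\begin{Proposition}\label{prop:static}
\begin{enumerate}[(a)]
\item Under $\pi$, $h$ converges in law to $\sqrt{\chi(s)}$ times a standard Brownian bridge.
\item For $f\in C_c(\cX)$ and $\phi\in C_c(0,1)$ we have $\ell^{-1}\sum_{x\in\Lambda}\phi(x_1/\ell)f_x\to\Pi_s(f)\int\phi$ in $L^1(\pi)$.
\item $\Pi_s$ is invariant and ergodic under $\Z^2$-translations. It is Gibbs, in the sense that $\Pi_s(f(\s^x))=\Pi_s(e^{-2\beta\s_x\Sigma_x}f)$ for $f\ge0$. Also $\Pi_s(\lambda_0^4)<\infty$.
\end{enumerate}
\end{Proposition}

For a fixed direction, part (a) is the invariance principle of~\cite{GI}. We need it along arbitrary sequences $s_\ell\to s$.

\begin{proof}
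Let $\mathbb Q$ be the law proportional to $q$ on contours from $z_L$ to $z_R$ in the plane. Tilt each piece in Theorem~\ref{th:oz} by the exponential of $(\bt_\ell-\bt)\cdot V$, where $V$ is its displacement. We obtain probability measures $\mathsf p_\ell\to\mathsf p$ with uniform exponential tails and mean displacement parallel to $\bn_\ell$. The total mass of $e^{\bt\cdot(z_R-z_L)}q$ is $e^{-o(\ell)}$. So up to an exponentially small error, $\mathbb Q$ is the law of a directed random walk bridge with steps $\mathsf p_\ell$ and two boundary pieces.

The local limit theorem for such walks has two standard consequences. First, the bridge satisfies the invariance principle, also conditionally on any fixed number of pieces at its two ends. Its variance is determined by the curvature of the Wulff shape at $\bt$, and equals $\chi(s)$. Second, the first two thirds of the bridge, and likewise the last two thirds, have bounded density with respect to the unconditioned walk. The law of large numbers for independent pieces then gives (b), in $\mathbb Q$-probability, for functions of $\g$ alone.

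We transfer these facts to $\pi$. In~\eqref{eq:q}, remove the edges of $\Delta(\g)$ one at a time, beginning with those within distance $n$ of $\{z_L,z_R\}$. Removing an edge $e$ divides $Z$ by $1+e^{-2\beta}\langle\s_e\rangle$, where $\langle\s_e\rangle$ is the dual correlation of its endpoints in the remaining graph. By the Lebowitz inequality and (ii), its values for $\Lambda^*$ and for the plane differ by $O(e^{-c\dist(e,(\Lambda^*)^c)})$.

Let $S_n$ be the sum of $e^{-c\dist(e,(\Lambda^*)^c)}$ over the edges of $\Delta(\g)$ at distance at least $n$ from $\{z_L,z_R\}$. The bound~\eqref{eq:visit} holds under both $\pi$ and $\mathbb Q$, and shows that $S_n$ has mean $O(e^{-cn})+o(1)$ under both. By~\eqref{eq:Z}, when $S_n$ is small,
\[
d\pi/d\mathbb Q=\Phi\,e^{O(S_n)},\qquad0\le\Phi\le Ce^{CS_0},
\]
where $\Phi$ depends only on the part of $\g$ within distance $n+2$ of its endpoints. Truncate $\Phi$ at a large constant and then take $n$ large. This approximates $\pi$ in total variation by $\mathbb Q$ times a bounded function of finitely many end pieces. Hence (a) holds, and so does (b) for functions of $\g$, with uniform integrability supplied by Lemma~\ref{lem:rough}.

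For general $f$, which we may take local, condition on $\g$. By~\eqref{eq:pure} the conditional variance of the sum in (b) is $O(|\g|/\ell^2)$. Moreover $\pi(f_x\mid\g)$ is within $Ce^{-cn}$ of a function of the part of $\g$ within distance $n$ of $x$, and the same function serves for $\Pi_s$. This proves (b).

Translation invariance follows from (b). The moment bound follows from Theorem~\ref{th:oz}, since the pieces are directed and have exponential tails. For $\Pi_s$-almost every configuration, the effect on $\g$ of flipping $\s_x$ is determined within a finite window. So the flip is almost everywhere continuous, and the Gibbs property passes from $\pi$ to $\Pi_s$ by (b). Finally, a translation-invariant event is invariant under shifting to the next piece. This shift is mixing, by the independence of the pieces and~\eqref{eq:pure}, and ergodicity follows.
\end{proof}

\section{A Liouville theorem for the infinite interface}\label{sec:liouville}

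Write $\Pi=\Pi_s$. Let $\omega\in L^1(\Pi)\cap L^2(\Pi)$ not depend on $\s_0$. We call $\omega$ \emph{harmonic} if
\begin{gather}
\nabla_z\omega_0=\nabla_0\omega_z\quad\text{for all }z\in\Z^2,\label{eq:H1}\\
\Pi\Big(w_0\,\omega\sum_x\nabla_0(\eta_xg_x)\Big)=0\quad\text{for all local $g$ not depending on $\s_0$}.\label{eq:H2}
\end{gather}
Formally, these say that $\omega_x=\nabla_xF$ for a function $F$ with $\cL F=0$.

\begin{Theorem}\label{th:liouville}
Any two non-negative harmonic functions are proportional.
\end{Theorem}

\begin{proof}
We work with functions that do not depend on $\s_0$, with scalar product $\langle f,g\rangle=\Pi(w_0fg)$.

\smallskip\noindent\emph{Step 1: an equation with positive coefficients.}
By~\eqref{eq:ibp} and translation invariance,~\eqref{eq:H2} reads
\[
\langle\omega,g\rangle+\sum_{z\ne0}\Pi(\eta_0\eta_z\,\omega_z\,g)=0 .
\]
If $z$ is not adjacent to $0$, put $\kappa_z=w_0w_z$. By~\eqref{eq:ibp} and~\eqref{eq:H1}, the $z$-th term is $\Pi(\kappa_z\nabla_z\omega\nabla_zg)$.

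If $z\sim0$, condition on all spins except $(\s_0,\s_z)=(a,b)$. Let $P_{ab}$ be the conditional probabilities, and let $Q_{ab}$ be $P_{ab}$ times the product of the flip rates $|\eta_0|$ and $|\eta_z|$. By detailed balance at $z$, the ratio $Q_{++}/Q_{+-}$ is the flip rate of $\s_0=+1$ when $\s_z=+1$, divided by the same rate when $\s_z=-1$. This ratio is less than one. The three analogous ratios are treated in the same way, so
\[
\max(Q_{++},Q_{--})<\min(Q_{+-},Q_{-+}).
\]
Let $\kappa_z$ be the midpoint of these two numbers. The conditional expectation of $\eta_0\eta_z\omega_zg$ is
\[
\sum_{a,b}ab\,Q_{ab}\,\omega_z(a)g(b)=\kappa_z\nabla_0\omega_z\nabla_zg-\sum_{a,b}|Q_{ab}-\kappa_z|\,\omega_z(a)g(b).
\]
Put $k_z=|Q_{\s_0\s_z}-\kappa_z|/P_{\s_0\s_z}$, and define a form $\cD$ and an operator $\mathsf K$ by
\[
\cD(f,g)=\sum_{z\ne0}\Pi(\kappa_z\nabla_zf\nabla_zg),\qquad\langle\mathsf Kf,g\rangle=\sum_{z\sim0}\Pi(k_z\,f_z\,g).
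\]
Using~\eqref{eq:H1} once more, we have shown that
\begin{equation}\label{eq:weak}
\langle\omega,g\rangle+\cD(\omega,g)=\langle\mathsf K\omega,g\rangle\qquad\text{for all local }g .
\end{equation}
The coefficient $k_z$ is a strictly positive local function, and its definition is symmetric in the two ends of the edge. Hence $\mathsf K$ is symmetric and bounded on $L^1$ and $L^2$, and $\mathsf Kf\ge cf_z$ for $f\ge0$ and $z\sim0$.

\smallskip\noindent\emph{Step 2: a fixed point equation.}
Let $\zeta^R=1\wedge(2-\dist(0,\g)/R)_+$ for $R\ge2$. This function does not depend on $\s_0$. With $\hat\lambda_z=\lambda_z(\s)+\lambda_z(\s^z)$ we have $|\nabla_z\zeta^R|\le R^{-1}\hat\lambda_z\mathbf 1\{|z|\le2R+\hat\lambda_z\}$. By Proposition~\ref{prop:static}(c), $\cD(\zeta^R,\zeta^R)$ is bounded in $R$.

The functions $\zeta^Rg$ with $g$ local therefore have finite energy, and their span is dense in $L^2$. So $\cD$, on its maximal domain, is a Dirichlet form. Its $1$-resolvent $\mathsf R$ is symmetric, injective, positivity preserving, and bounded on $L^1$ and $L^2$.

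Let $\omega'=\mathsf{RK}\omega\in L^1\cap L^2$. Test its defining equation against $\zeta^Rg$ and let $R\to\infty$. The gradient of $\zeta^R$ is bounded in $L^2$ and tends to zero pointwise, hence weakly. By~\eqref{eq:prod}, we get $\langle\omega',g\rangle+\cD(\omega',g)=\langle\mathsf K\omega,g\rangle$ for local $g$.

For $f\in L^1$ and local $g$,~\eqref{eq:ibp} gives $\cD(f,g)=-\langle f,\cL'g\rangle$, where $\cL'$ is a spin-flip generator on $\{\pm1\}^{\Z^2\setminus\{0\}}$ with bounded finite-range rates. Comparing with~\eqref{eq:weak}, the finite signed measure $(\omega-\omega')w_0\Pi$ annihilates $(1-\cL')g$ for all local $g$. These functions are dense among continuous functions~\cite[Theorem~I.3.9]{Lig}. We conclude that
\[
\omega=\mathsf{RK}\omega .
\]

\noindent\emph{Step 3: Perron--Frobenius.}
If $f\ge0$, then $\mathsf Rf>0$ almost everywhere on $\{f>0\}$. Indeed, for $E=\{\mathsf Rf=0\}$ we have $\langle f\mathbf 1_E,\mathsf R(f\mathbf 1_E)\rangle\le\langle f\mathbf 1_E,\mathsf Rf\rangle=0$, so $f\mathbf 1_E=0$. Now let $f\ge0$ be a fixed point of $\mathsf{RK}$. Then $\{f>0\}\supset\{f_z>0\}$ for all $z\sim0$, so this set is translation invariant. By ergodicity, either $f=0$ or $f>0$ almost everywhere.

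Let $\omega,\tilde\omega\ge0$ be harmonic and nonzero, and choose $a$ so that $f=\tilde\omega-a\omega$ has $\Pi(f)=0$. From $f=\mathsf{RK}f$ we get $f_+\le\mathsf{RK}f_+$. By symmetry,
\[
\langle\mathsf K\omega,\mathsf{RK}f_+-f_+\rangle=\langle\mathsf{RK}\omega,\mathsf Kf_+\rangle-\langle\omega,\mathsf Kf_+\rangle=0 .
\]
Since $\mathsf K\omega>0$, the function $f_+$ is a fixed point. So $f\le0$ or $f>0$ almost everywhere, and $\Pi(f)=0$ forces $f=0$.
\end{proof}

\section{Proof of Theorem~\ref{th:she}}\label{sec:she}

\subsection{Tightness}\label{sec:tight}
Let $1\le t\le\ell^2$, and let $A$ be the average of $H_j-s_\ell j$ over an interval $I\ni i$ of $n\asymp\sqrt t$ columns. By Lemma~\ref{lem:rough}, $\|A-(H_i-s_\ell i)\|_p\le C_p\sqrt n$. By~\eqref{eq:gradH},
\[
\Big\|\sum_x(\nabla_xA)^2\Big\|_p\le\frac C{n^2}\sum_j\big\|N_j^5\,\mathbf 1\{N_j\ge\dist(j,I)\}\big\|_p\le\frac{C_p}n .
\]
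For the stationary dynamics $Z$, the increment $A(Z_t)-A(Z_0)$ is half the difference of the Dynkin martingales of $A$ for $Z$ and for its time reversal~\cite{LZ}. The Burkholder--Rosenthal inequality bounds its $L^p$ norm by $C_p\sqrt{t/n}$. Hence
\[
\|H_i(Z_t)-H_i(Z_0)\|_p\le C_pt^{1/4}.
\]
By~\eqref{eq:gradH}, the total variation of $H_i$ over a unit time interval has bounded moments. Kolmogorov's criterion now shows that $(h_t)$ is tight in the uniform topology, with continuous limits.

\subsection{Monotone observables}
Let $\cB=\{x\in\Lambda:|x_2-s_\ell x_1|\le\ell^{3/5}\}$. For $\psi\in C_c^\infty(0,1)$ write $\psi_x=\psi(x_1/\ell)$ and
\[
Y(\psi)=\frac1{2m\ell^{3/2}}\sum_{x\in\cB}\psi_x\s_x .
\]
In this section $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(0,1)$. Conditioning on $\g$ and using~\eqref{eq:pure} and Lemma~\ref{lem:rough}, we get
\begin{equation}\label{eq:Y}
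\|Y(\psi)-\langle h,\psi\rangle\|_2\le C\ell^{-1/2}.
\end{equation}
A \emph{cylinder function} is $G=g(Y(\psi^1),\dots,Y(\psi^n))$, where $g$ is smooth and bounded with bounded derivatives. We use the same letter for $g(\langle h,\psi^1\rangle,\dots,\langle h,\psi^n\rangle)$. Put $G^j=\partial_jg$ and $\partial_\phi G=\sum_jG^j\langle\phi,\psi^j\rangle$. Then
\begin{equation}\label{eq:gradG}
\nabla_xG=\mathbf 1_{x\in\cB}\Big(\frac1{m\ell^{3/2}}\sum_jG^j\psi^j_x+O(\ell^{-3})\Big).
\end{equation}
Let $\bE$ denote expectation for the bridge in Proposition~\ref{prop:static}(a). The adjoint of $\partial_\phi$ is
$\partial_\phi^*G=-\chi(s)^{-1}\langle h,\phi''\rangle G-\partial_\phi G$.

Fix a cylinder function $f$ with all $\psi^j\ge0$ and $g$ increasing. Fix $t>0$ and put $F=F_t=e^{t\ell^2\cL}f$. By monotonicity and the spectral theorem,
\begin{equation}\label{eq:F}
\nabla_xF\ge0,\qquad\cE(F,F)+\|\cL F\|_2\le C/(t\ell^2).
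\end{equation}
Constants may now depend on $t$. We first show that $F$ is essentially a function of $h$. The argument is that of~\cite{CT}: a monotone map commuting with translations is non-expansive.

\begin{Lemma}\label{lem:lip}
There are uniformly bounded, uniformly Lipschitz functions $\mathsf F_\ell$ on $C[0,1]$ with $\|F-\mathsf F_\ell(h)\|_2\le C\ell^{-2/5}$.
\end{Lemma}

\begin{proof}
Call $\s$ \emph{typical} if, given $Z_0=\s$, the conclusion of Lemma~\ref{lem:relax}(b) fails with probability at most $1/\ell$. A sample of $\pi$ is typical w.o.p.

Let $\s,\s'$ be typical and put $n=\max_i|H_i(\s)-H_i(\s')|+2r^3$. Let $Z$ start from $\s$. Translate $\s'$, its box and its b.c.\ down by $n$, and let $Z'$ be the resulting dynamics. Regard each process as frozen to $+$ below its box and to $-$ above it.

Every site of both boxes is at least $r^3$ below the height function of $Z_0$ or at least $r^3$ above that of $Z_0'$. So with probability at least $1-2/\ell$, at every such site either $Z_r$ agrees with its all-plus version or $Z'_r$ agrees with its all-minus version. The boundary conditions are ordered, so in both cases $Z'_r\le Z_r$. This order then persists.

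A vertical translation by $n$ changes each $Y(\psi)$ by $O(n\ell^{-1/2})$. Therefore
\[
F(\s')\le F(\s)+C\big(\|h(\s)-h(\s')\|_\infty+\ell^{-2/5}\big).
\]
Take $\mathsf F_\ell(\cdot)=\|f\|_\infty\wedge\min_{\s\text{ typical}}\big(F(\s)+C\|h(\s)-\cdot\,\|_\infty\big)$.
\end{proof}

Next we show that the gradient of $F$ is concentrated near the interface.

\begin{Lemma}\label{lem:mass}
We have $\sqrt\ell\sum_x\pi(\nabla_xF)\le C$, and
\[
\lim_{n\to\infty}\limsup_{\ell\to\infty}\ \sqrt\ell\sum_x\pi\big(\nabla_xF\,;\,\dist(x,\g)>n\big)=0 .
\]
\end{Lemma}

\begin{proof}
Let $R$ be a positive integer and $\zeta(j)=1\wedge(|j|/R-1)_+$. Define
\[
U_i(n)=\sum_{j:(i,j)\in\Lambda}\zeta(j-n)\big(\s_{(i,j)}+m\sgn(j-n)\big),\qquad U=\sum_iU_i(H_i).
\]
Given $\g$, the variable $U$ has variance $O(\ell^2)$ and mean $O(\sum_iN_i)$. So $\|U\|_2\le C\ell$, and~\eqref{eq:F} gives $|\cE(F,U)|\le C/\ell$.

Write $\nabla_xU=2\zeta(x_2-H_{x_1})+e_x$. The error $e_x$ vanishes unless $x$ has a corner on $\g$, and
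\[
|e_x|\le\tfrac2R|\nabla_xH_{x_1}|+\sum_i\big|U_i(H_i(\s^x))-U_i(H_i(\s))\big|,
\]
where $U_i(\cdot)$ is evaluated with the spins of $\s$. The increment $U_i(n+1)-U_i(n)$ is the average of $\s-m$ over the $R$ sites of column $i$ at heights in $(n-2R,n-R]$, minus the average of $\s+m$ over those in $(n+R,n+2R]$. It is bounded by $4$, so $\sum_{x_1=i}e_x^2\le CN_i^5$.

Let $n-H_i$ be fixed and let $i$ be at distance at least $\sqrt\ell$ from the side walls. Conditioning on $\g$ and using~\eqref{eq:pure} and Lemma~\ref{lem:rough}, the increment has second moment $O(1/R)+o(1)$. Truncating $N_i$ at a large constant, we conclude that
\[
\eps(R):=\limsup_{\ell\to\infty}\ \ell^{-1}\sum_x\pi(e_x^2)\longrightarrow0\qquad(R\to\infty).
\]
Since $\nabla_xF\ge0$, Cauchy--Schwarz and~\eqref{eq:F} give
\[
\sqrt\ell\sum_x\pi\big(\nabla_xF\,;\,|x_2-H_{x_1}|\ge2R\big)\le C\sqrt{\eps(R)}+o(1).
\]
They also give, for every $n\ge0$,
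\[
\sqrt\ell\sum_x\pi\big(\nabla_xF\,;\,|x_2-H_{x_1}|<2R,\ N_{x_1}>n\big)\le C\big(R\max_i\pi(N_i>n)\big)^{1/2}.
\]
The remaining sites are within distance $2R+n$ of $\g$, and both claims follow.
\end{proof}

For a cylinder function $G\ge0$ and $0\le\phi\in C_c^\infty(0,1)$, define a positive measure on $\cX$ by
\[
\nu^{G,\phi}_\ell(g)=\sqrt\ell\sum_{x\in\cB}\phi_x\,\pi\big(G\,g_x\nabla_xF\big).
\]
By Lemma~\ref{lem:mass} these measures are bounded and tight. Summing over $\Lambda$ instead of $\cB$ changes them by $o(1)$.

\begin{Lemma}\label{lem:harm}
Every limit point of $\nu_\ell^{G,\phi}$ equals $\omega\,\Pi_s$ for a harmonic function $\omega\ge0$.
\end{Lemma}

\begin{proof}
For $g\in C_c(\cX)$, Cauchy--Schwarz,~\eqref{eq:F} and Proposition~\ref{prop:static}(b) give $\limsup|\nu_\ell(g)|\le C\,\Pi_s(g^2)^{1/2}$. So a limit point has a density $\omega\in L^1\cap L^2$.

The function $\nabla_xF$ does not depend on $\s_x$, and $\nabla_{x+z}\nabla_xF=\nabla_x\nabla_{x+z}F$. Multiply these identities by $\sqrt\ell\,\phi_xGg_x$ with $g$ local, move the outer gradient by~\eqref{eq:ibp}, and sum over $x$. The errors come from $\nabla G=O(\ell^{-3/2})$, from $\phi_{x+z}-\phi_x=O(1/\ell)$, and from the edges of $\cB$. They vanish in the limit by Lemma~\ref{lem:mass}. Hence $\omega$ does not depend on $\s_0$ and satisfies~\eqref{eq:H1}.

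For~\eqref{eq:H2}, put $A=\sum_{x\in\cB}\phi_x\eta_xg_x$. Distant terms are orthogonal, so $\|A\|_2\le C\ell^{4/5}$. By~\eqref{eq:prod},
\[
\sqrt\ell\sum_z\pi(w_zG\,\nabla_zF\,\nabla_zA)=-\sqrt\ell\,\pi(GA\,\cL F)-\sqrt\ell\sum_{z\in\cB}\pi\big(w_zA(\s^z)\nabla_zF\,\nabla_zG\big).
\]
The first term on the right is $O(\ell^{-7/10})$. Since $\|\sum_{z\in\cB}\nabla_zF\|_2\le C|\cB|^{1/2}/\ell\le C\ell^{-1/5}$, the second is $O(\ell^{-2/5})$. The left side is $\nu_\ell\big(w_0\sum_x\nabla_0(\eta_xg_x)\big)+o(1)$.
\end{proof}

\subsection{A conservation law}
By Theorem~\ref{th:liouville}, a limit of $\nu_\ell^{G,\phi}$ is known up to a scalar. We compute this scalar by testing against $w_0\Theta_0$, where
\[
\Theta_x=\s_{x-e_2}-\s_{x+e_2}.
\]
When $\Theta_x\ne0$ the two vertical neighbors of $x$ cancel, so that $\tanh\beta\Sigma_x=\frac12\tanh(2\beta)(\s_{x-e_1}+\s_{x+e_1})$. Therefore
\[
\eta_x\Theta_x=\tfrac12\s_x\Theta_x-\tfrac14\tanh(2\beta)\,(\s_{x-e_1}+\s_{x+e_1})\Theta_x .
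\]
Sum this over a column. The first term telescopes, and summation by parts in the second gives
\begin{equation}\label{eq:kunsch}
J_i:=\sum_{x_1=i}\eta_x\Theta_x=T_i-T_{i-1}+b_i,\qquad T_i=-\tfrac14\tanh(2\beta)\sum_{x_1=i}\s_{x+e_1}\Theta_x .
\end{equation}
Here $b_i$ is a sum of two bounded local functions at the top and bottom of the column. For $\phi\in C_c^\infty(0,1)$ let $\phi_i=\phi(i/\ell)$ and $W=\sqrt\ell\sum_i\phi_iJ_i$. By~\eqref{eq:ibp}, for every function $A$,
\begin{equation}\label{eq:W}
\pi(WA)=\sqrt\ell\sum_x\phi_x\,\pi(w_x\Theta_x\nabla_xA).
\end{equation}

The next lemma says that, on macroscopic observables, the right side of~\eqref{eq:W} acts as a vertical shift of the interface at a nonzero speed.

\begin{Lemma}\label{lem:speed}
There is $v(s)\ge m/\cosh^22\beta$ such that, for all $\psi\in C_c(0,1)$,
\[
\ell^{-1}\sum_{x\in\cB}\psi_xw_x\Theta_x\to v(s)\int\psi\qquad\text{in }L^1(\pi).
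\]
\end{Lemma}

\begin{proof}
Given $\g$, the variance of the left side is $O(\ell^{-2/5})$. By reflection, $w_0\Theta_0$ has mean zero in both pure phases. So for $\psi_x\neq0$ the conditional mean of $w_x\Theta_x$ is $O(e^{-c\dist(x,\g)})$, up to a negligible term. Convergence follows from Proposition~\ref{prop:static}(b) by truncating at $\dist(x,\g)\le n$.

For the lower bound, condition on the row through $x$. The b.c.\ decrease with height. By FKG, the reflection of the configuration below this row dominates the configuration above it, so $\Theta_x$ has non-negative conditional mean. On $\{\Theta_x\ne0\}$ the weight $w_x$ equals a function of the row that is at least $1/(4\cosh^22\beta)$. Hence $\pi(w_x\Theta_x)\ge\pi(\Theta_x)/(4\cosh^22\beta)$. The sum of $\pi(\Theta_x)$ over a column of $\cB$ telescopes to $4m+o(1)$.
\end{proof}

Write $\bar A=\pi(A\mid\g)$. We do not bound $W$ itself in $L^2$, because it includes the fluctuations of the bulk. It will be enough to bound $\bar W$.

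\begin{Lemma}\label{lem:Wbar}
$\|\bar W\|_2\le C$.
\end{Lemma}

\begin{proof}
Put $A=\eta_x\Theta_x$, and let $B$ be a function of a bounded number of spins near $y$, not including $\s_x$. Then $\pi(AB)=0$, so $\pi(\bar A\bar B)=-\pi(\Cov(A,B\mid\g))$. If $x$ is not frozen, both $\bar A$ and this conditional covariance vanish. By~\eqref{eq:pure},
\begin{equation}\label{eq:AB}
|\pi(\bar A\bar B)|\le C\,\pi(x\text{ is frozen})\,e^{-c|x-y|}.
\end{equation}
Let $C_{ij}=\pi(\bar J_i\bar J_j)$. Using~\eqref{eq:AB} for $|i-j|\ge2$, and $|\bar J_i|\le2N_i$ otherwise, we get $|C_{ij}|\le Ce^{-c|i-j|}$.

Let $I=\{2,\dots,\ell-2\}$. By~\eqref{eq:kunsch}, $\sum_{j\in I}J_j=T_{\ell-2}-T_1+\sum_jb_j$. Suppose that $\phi_i\ne0$. Then $\pi(\bar J_i\bar T_1)$ and $\pi(\bar J_i\bar T_{\ell-2})$ are negligible by~\eqref{eq:AB}. So is $\pi(\bar J_i\bar b_j)$, because $\pi(J_i)=0$ and $\bar b_j$ is constant up to a negligible error. Thus $\sum_{j\in I}C_{ij}$ is negligible, and
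\[
\pi(\bar W^2)=\ell\sum_{i\in I}\phi_i^2\sum_{j\in I}C_{ij}-\frac\ell2\sum_{i,j\in I}(\phi_i-\phi_j)^2C_{ij}\le C.\qedhere
\]
\end{proof}

By Lemma~\ref{lem:lip}, the Arzel\`a--Ascoli theorem and the tightness of $h$, every subsequence has a further one along which $\|F-\mathsf F(h)\|_2\to0$ for a bounded Lipschitz function $\mathsf F$.

\begin{Lemma}\label{lem:scalar}
Along such a subsequence, $\displaystyle\nu_\ell^{G,\phi}(w_0\Theta_0)\to\frac{v(s)}m\,\bE[\mathsf F\,\partial_\phi^*G]$.
\end{Lemma}

\begin{proof}
By~\eqref{eq:W} and~\eqref{eq:prod},
\[
\nu^{G,\phi}_\ell(w_0\Theta_0)=\pi(WGF)-\sqrt\ell\sum_x\phi_x\,\pi\big(w_x\Theta_xF(\s^x)\nabla_xG\big)+o(1).
\]
By Lemma~\ref{lem:mass} we may replace $F(\s^x)$ by $F$. By~\eqref{eq:gradG} and Lemma~\ref{lem:speed}, the subtracted term then tends to $\frac vm\bE[\mathsf F\partial_\phi G]$. It remains to prove that
\begin{equation}\label{eq:WGF}
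\pi(WGF)\to\tfrac vm\,\bE[G\,\mathsf F\,\partial_\phi^*1].
\end{equation}

For a cylinder function $G'$,~\eqref{eq:W} and Lemma~\ref{lem:speed} give
$\pi(WG')\to\frac vm\bE[\partial_\phi G']=\frac vm\bE[G'\partial_\phi^*1]$.
We claim that
\begin{equation}\label{eq:bulk}
\pi\big((W-\bar W)A\big)\to0\qquad\text{for }A=GF\text{ and for }A=G'.
\end{equation}
Given this, Lemma~\ref{lem:Wbar} yields $\limsup|\pi(WGF)-\pi(WG')|\le C\,\bE[(G\mathsf F-G')^2]^{1/2}$. Since cylinder functions are dense,~\eqref{eq:WGF} follows.

To prove~\eqref{eq:bulk}, use~\eqref{eq:kunsch} to write
\[
W=\sqrt\ell\sum_i(\phi_i-\phi_{i+1})T_i+\sqrt\ell\sum_i\phi_ib_i=W'+W'',
\]
where $W'$ collects the local terms located at $|x_2-s_\ell x_1|\le3\ell^{3/5}$. There are $O(\ell^{8/5})$ of these, with coefficients $O(\ell^{-1/2})$. So $\|W'-\bar W'\|_2\le C\ell^{3/10}$ by~\eqref{eq:pure}. By~\eqref{eq:Y} and Lemma~\ref{lem:lip}, $\|A-\bar A\|_2\le C\ell^{-2/5}$. Thus $W'$ contributes $O(\ell^{-1/10})$ to~\eqref{eq:bulk}.

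W.o.p.\ $\g$ stays in $\cB$, so $\bar W''$ is constant up to a negligible error. It therefore suffices to bound $\Cov(W'',A)$. Let $M$ be the sum of the spins in $\cB$, and $M''$ the sum of those with $|x_2-s_\ell x_1|\ge2\ell^{3/5}$. The functions $C(F+M)\pm A$ and $\ell M''\pm W''$ are increasing, so by FKG
\[
|\Cov(W'',A)|\le C\ell\,\Cov(F+M,M'').
\]
Moreover $\frac d{dt}\Cov(F_t,M'')=-\ell^2\cE(F_t,M'')\le0$. Hence $\Cov(F,M'')\le\Cov(f,M'')\le\Cov(M,M'')$. The last covariance is negligible, by conditioning on $\g$ and using~\eqref{eq:pure}.
\end{proof}

\subsection{Identification of the limit}
Take $G=1$, and choose $f,\phi$ with $\bE[f\,\partial_\phi^*1]=\bE[\partial_\phi f]>0$. By \S\ref{sec:tight}, $\bE[\mathsf F\,\partial^*_\phi1]>0$ when $t$ is small. Lemmas~\ref{lem:harm} and~\ref{lem:scalar} therefore produce a harmonic function $\omega_s\ge0$ with $\Pi_s(w_0\Theta_0\omega_s)>0$. By Theorem~\ref{th:liouville} it is unique up to a scalar, so
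\begin{equation}\label{eq:mu}
\mu(s)=\frac{v(s)}{m^2}\cdot\frac{\Pi_s(w_0\,\omega_s)}{\Pi_s(w_0\Theta_0\,\omega_s)}
\end{equation}
depends only on $s$. Since $|\Theta_0|\le2$, Lemma~\ref{lem:speed} gives $\mu(s)\ge(2m\cosh^22\beta)^{-1}$.

Return to general $f$ and $t>0$. Every limit point of $\nu_\ell^{G,\phi}$ is a multiple of $\omega_s\Pi_s$. So along the subsequence of Lemma~\ref{lem:scalar},
\[
\nu_\ell^{G,\phi}(w_0)\to m\,\mu(s)\,\bE[\mathsf F\,\partial_\phi^*G].
\]
By linearity this holds without sign conditions on $G$ and $\phi$. By~\eqref{eq:gradG} and Lemma~\ref{lem:mass}, for every cylinder function $G$,
\[
\ell^2\cE(F,G)=\frac1m\sum_j\nu_\ell^{G^j,\psi^j}(w_0)+o(1)\longrightarrow-\bE[\mathsf F\,\mathsf LG],\qquad\mathsf LG:=-\mu(s)\sum_j\partial^*_{\psi^j}G^j .
\]
The operator $\mathsf L$ is the generator of~\eqref{eq:she}. As the initial subsequence was arbitrary,
\[
\tfrac d{dt}\pi(F_tG)-\pi\big(F_t\,\mathsf LG(h)\big)\to0\qquad\text{for every }t>0 .
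\]
By~\eqref{eq:F} this expression is bounded for $t$ in compact subsets of $(0,\infty)$. Hence every limit point of the process $(h_t)$ satisfies
\begin{equation}\label{eq:fp}
\mathbb E\big[f(h_0)\big(G(h_t)-G(h_0)\big)\big]=\int_0^t\mathbb E\big[f(h_0)\,\mathsf LG(h_{t'})\big]\,dt' .
\end{equation}

Each $h_t$ is a Brownian bridge, for which $\psi\mapsto\langle h,\psi''\rangle$ is continuous from $H^1_0$ to $L^2$. So~\eqref{eq:fp} extends to $G=e^{i\langle h,\psi\rangle}$ with $\psi$ a finite combination of the functions $\sin(\pi j\xi)$. It then becomes a first-order linear equation for the Fourier transform of finitely many modes, which has a unique solution. The functions $f$ considered determine the law of $h_0$. Thus the two-time distributions converge to those of~\eqref{eq:she}.

Let $\mathsf P_t$ be the semigroup of~\eqref{eq:she}, and let $A$ be a bounded continuous function of $h$. Expanding the square and using reversibility, the convergence of two-time distributions gives $\|e^{t\ell^2\cL}A-\mathsf P_tA\|_{L^2(\pi)}\to0$. By the Markov property all finite-dimensional distributions converge. Together with \S\ref{sec:tight}, this proves the convergence in Theorem~\ref{th:she}.

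By~\eqref{eq:Y} the limit does not depend on the splitting rule, so reflection in a vertical line shows that $\mu$ is even. Finally, the convergence holds along every sequence $s_\ell\to s$. A diagonal argument then shows that the law of the solution of~\eqref{eq:she} is continuous in $s$, and hence so is $\mu$. \qed

\begin{thebibliography}{99}\small
\bibitem{BG} G.~Barles and C.~Georgelin, A simple proof of convergence for an approximation scheme for computing motions by mean curvature, \emph{SIAM J. Numer. Anal.} 32 (1995).
\bibitem{BS} G.~Barles and P.~E. Souganidis, A new approach to front propagation problems: theory and applications, \emph{Arch. Rational Mech. Anal.} 141 (1998).
\bibitem{BM} T.~Bodineau and F.~Martinelli, Some new results on the kinetic Ising model in a pure phase, \emph{J. Stat. Phys.} 109 (2002).
\bibitem{BLP} J.~Bricmont, J.~L. Lebowitz and C.-E. Pfister, On the local structure of the phase separation line in the two-dimensional Ising system, \emph{J. Stat. Phys.} 26 (1981).
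\bibitem{CIV1} M.~Campanino, D.~Ioffe and Y.~Velenik, Ornstein--Zernike theory for finite range Ising models above $T_c$, \emph{Probab. Theory Related Fields} 125 (2003).
\bibitem{CIV2} M.~Campanino, D.~Ioffe and Y.~Velenik, Fluctuation theory of connectivities for subcritical random cluster models, \emph{Ann. Probab.} 36 (2008).
\bibitem{CCS} J.~T. Chayes, L.~Chayes and R.~H. Schonmann, Exponential decay of connectivities in the two-dimensional Ising model, \emph{J. Stat. Phys.} 49 (1987).
\bibitem{CGG} Y.-G. Chen, Y.~Giga and S.~Goto, Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations, \emph{J. Differential Geom.} 33 (1991).
\bibitem{CT} M.~G. Crandall and L.~Tartar, Some relations between nonexpansive and order preserving mappings, \emph{Proc. Amer. Math. Soc.} 78 (1980).
\bibitem{DOPT} A.~De Masi, E.~Orlandi, E.~Presutti and L.~Triolo, Glauber evolution with Kac potentials I, \emph{Nonlinearity} 7 (1994).
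\bibitem{FS} T.~Funaki and H.~Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, \emph{Comm. Math. Phys.} 185 (1997).
\bibitem{Gage} M.~E. Gage, Evolving plane curves by curvature in relative geometries, \emph{Duke Math. J.} 72 (1993).
\bibitem{GG} S.~Ganguly and R.~Gheissari, Polynomial mixing for 2D Ising with plus boundary conditions, arXiv:2611.31180.
\bibitem{GMP} N.~Gantert, P.~Mathieu and A.~Piatnitski, Einstein relation for reversible diffusions in a random environment, \emph{Comm. Pure Appl. Math.} 65 (2012).
\bibitem{GS} R.~Gheissari and A.~Sly, Rapid phase ordering of Ising dynamics on $\Z^2$, arXiv:2605.08052.
\bibitem{GOS} G.~Giacomin, S.~Olla and H.~Spohn, Equilibrium fluctuations for $\nabla\varphi$ interface model, \emph{Ann. Probab.} 29 (2001).
\bibitem{Giga} Y.~Giga, \emph{Surface Evolution Equations: A Level Set Approach}, Birkh\"auser, 2006.
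\bibitem{GGIS} Y.~Giga, S.~Goto, H.~Ishii and M.-H. Sato, Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains, \emph{Indiana Univ. Math. J.} 40 (1991).
\bibitem{GB} C.~Godr\`eche and A.~J. Bray, Nonequilibrium stationary states and phase transitions in directed Ising models, \emph{J. Stat. Mech.} (2009).
\bibitem{GI} L.~Greenberg and D.~Ioffe, On an invariance principle for phase separation lines, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 41 (2005).
\bibitem{HF} D.~A. Huse and D.~S. Fisher, Dynamics of droplet fluctuations in pure and random Ising systems, \emph{Phys. Rev. B} 35 (1987).
\bibitem{IOSV} D.~Ioffe, S.~Ott, S.~Shlosman and Y.~Velenik, Critical prewetting in the 2d Ising model, \emph{Ann. Probab.} 50 (2022).
\bibitem{KS} M.~A. Katsoulakis and P.~E. Souganidis, Generalized motion by mean curvature as a macroscopic limit of stochastic Ising models with long range interactions and Glauber dynamics, \emph{Comm. Math. Phys.} 169 (1995).
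\bibitem{Kun} H.~K\"unsch, Non reversible stationary measures for infinite interacting particle systems, \emph{Z. Wahrsch. Verw. Gebiete} 66 (1984).
\bibitem{LST1} H.~Lacoin, F.~Simenhaus and F.~L. Toninelli, Zero-temperature 2D stochastic Ising model and anisotropic curve-shortening flow, \emph{J. Eur. Math. Soc.} 16 (2014).
\bibitem{LST2} H.~Lacoin, F.~Simenhaus and F.~L. Toninelli, The heat equation shrinks Ising droplets to points, \emph{Comm. Pure Appl. Math.} 68 (2015).
\bibitem{LR} J.~L. Lebowitz and H.~Rost, The Einstein relation for the displacement of a test particle in a random environment, \emph{Stochastic Process. Appl.} 54 (1994).
\bibitem{Lif} I.~M. Lifshitz, Kinetics of ordering during second-order phase transitions, \emph{Soviet Phys. JETP} 15 (1962).
\bibitem{Lig} T.~M. Liggett, \emph{Interacting Particle Systems}, Springer, 1985.
\bibitem{LMST} E.~Lubetzky, F.~Martinelli, A.~Sly and F.~L. Toninelli, Quasi-polynomial mixing of the 2D stochastic Ising model with ``plus'' boundary up to criticality, \emph{J. Eur. Math. Soc.} 15 (2013).
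\bibitem{LZ} T.~J. Lyons and W.~Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, \emph{Ast\'erisque} 157--158 (1988).
\bibitem{Mar94} F.~Martinelli, On the two-dimensional dynamical Ising model in the phase coexistence region, \emph{J. Stat. Phys.} 76 (1994).
\bibitem{Mar99} F.~Martinelli, Lectures on Glauber dynamics for discrete spin models, Lecture Notes in Math. 1717, Springer, 1999.
\bibitem{MT} F.~Martinelli and F.~L. Toninelli, On the mixing time of the 2D stochastic Ising model with ``plus'' boundary conditions at low temperature, \emph{Comm. Math. Phys.} 296 (2010).
\bibitem{NS} A.~Naddaf and T.~Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, \emph{Comm. Math. Phys.} 183 (1997).
\bibitem{OV1} S.~Ott and Y.~Velenik, Potts models with a defect line, \emph{Comm. Math. Phys.} 362 (2018).
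\bibitem{OV2} S.~Ott and Y.~Velenik, Asymptotics of even--even correlations in the Ising model, \emph{Probab. Theory Related Fields} 175 (2019).
\bibitem{PW} Y.~Peres and P.~Winkler, Can extra updates delay mixing?, \emph{Comm. Math. Phys.} 323 (2013).
\bibitem{PV1} C.-E. Pfister and Y.~Velenik, Large deviations and continuum limit in the 2D Ising model, \emph{Probab. Theory Related Fields} 109 (1997).
\bibitem{PV2} C.-E. Pfister and Y.~Velenik, Interface, surface tension and reentrant pinning transition in the 2D Ising model, \emph{Comm. Math. Phys.} 204 (1999).
\bibitem{Posta} G.~Posta, Equilibrium fluctuations for a one-dimensional interface in the solid on solid approximation, \emph{Electron. J. Probab.} 10 (2005).
\bibitem{Spohn} H.~Spohn, Interface motion in models with stochastic dynamics, \emph{J. Stat. Phys.} 71 (1993).
\bibitem{Var} S.~R.~S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, in \emph{Asymptotic Problems in Probability Theory}, Pitman Res. Notes Math. 283, 1993.
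\end{thebibliography}

\end{document}
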